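\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\title{On the formation of shocks in viscous conservation laws with rough flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a uniformly parabolic scalar conservation law whose flux is driven by a continuous path can form shocks from smooth data. We also find the necessary and sufficient condition on a modulus of continuity of the path that rules this out, for all fluxes and in all dimensions. It is an integral test with threshold $\sqrt{\tau\log\log(1/\tau)}$. Fractional Brownian motion produces shocks with positive probability exactly when its Hurst index $H$ is less than $1/2$. For the Burgers equation, on an event of positive probability, the shock times then form a set of dimension $H$.
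\end{abstract}

\section{Introduction}

This paper is about the viscous conservation law
\begin{equation}\label{e:main}
\mathrm du+\dv\big(A(u)\circ \mathrm dW\big)=\Delta u\dd t\qquad\text{in }\R^n\times(0,1].
\end{equation}
The flux $A:\R\to\R^{n\times m}$ is smooth, the initial value $u_0$ is bounded, and the path $W:[0,1]\to\R^m$ is only continuous. The model case is the Burgers equation
\begin{equation}\label{e:burgers}
\mathrm du+u\,u_x\circ\mathrm dW=u_{xx}\dd t .
\end{equation}

When $W$ is $C^1$, the viscosity keeps the solution smooth in $x$. The question we address is whether viscosity still prevents shocks when $W$ is rough. During a time $\tau$, the flux moves different values of $u$ apart by an amount comparable to the increment of $W$, whereas diffusion acts over a distance $\sqrt\tau$. The H\"older exponent $1/2$ is therefore critical. Scaling does not decide what happens below it, since the flux term is invisible to all $L^p$ energy identities and a compression is largely undone when the path turns back.

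The pathwise theory of conservation laws is due to Lions, Perthame and Souganidis \cite{LPS}. It was extended to equations with diffusion by Gess and Souganidis \cite{GS} and by Fehrman and Gess \cite{FG}. The regularity obtained in this theory is measured in Sobolev norms integrated in time. In such norms roughness can even help: for the inviscid equation with fractional Brownian flux, the estimates of Chouk and Gess \cite{CG} improve as the Hurst index decreases. H\"older estimates are known for parabolic equations with Brownian transport noise whose coefficients are smooth in $x$ \cite{ASV}, but in \eqref{e:main} the coefficient is $A'(u)$. The result closest to our question is that of Gassiat and Gess \cite{GG}. Their bounds for quadratic Hamilton--Jacobi equations correspond to Lipschitz bounds for \eqref{e:burgers} except at the times when $W$ attains its running maximum or minimum; see \cite{HKRS} for inviscid conservation laws. These bounds do not say whether a viscous solution is actually singular at those times. We are not aware of an earlier criterion that decides this.

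We show that shocks do form, and we locate the threshold. Let $h$ be a concave modulus of continuity. By Theorem \ref{t:sharp}, all solutions of all equations \eqref{e:main} driven by paths with modulus $h$ are continuous in $x$ at every positive time if and only if
\begin{equation}\label{e:test}
\int_0^1\exp\left(-C\,\frac{h(\tau)^2}{\tau}\right)\frac{\mathrm d\tau}{\tau}=\infty\qquad\text{for every }C>0 .
\end{equation}
This holds if $h(\tau)=o\big(\sqrt{\tau\log\log(1/\tau)}\big)$, and it fails for every positive multiple of $\sqrt{\tau\log\log(1/\tau)}$. The condition has the form of Petrovsky's test \cite{P} for a boundary point of the heat equation, although no boundary is present here. The sufficiency is a consequence of Theorem \ref{t:continuity}, a pointwise criterion that involves only the oscillation of $W$ just before the time in question.

Shocks are not confined to specially designed paths. If $W$ is a fractional Brownian motion with Hurst index $H<1/2$, then every flux that is not affine produces shocks from smooth data with positive probability (Theorem \ref{t:fbm}). They occur on a set of times of Hausdorff dimension $H$, which is the largest possible dimension for \eqref{e:burgers}.

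The continuity is proved by decay of oscillation. We evaluate test functions and barriers at $x-A'(u)W_t$, which removes $\mathrm dW$ from all computations. This use of characteristics comes from \cite{LS} and \cite{LPS}. The device of cancelling a critical transport term with a moving barrier, in order to reduce the oscillation, is used by Silvestre in \cite{S}. We combine these with De Giorgi's method \cite{DG,LSU}, truncating at variable levels as in \cite{CV}. What we need to add is that the gain at one scale depends only on the oscillation of $W$ at that scale, however rough the path is at finer scales, and that this dependence is Gaussian.

To construct shocks we take a monotone solution and regard its slope as a function of $u$, as in Crocco's transformation. We then bound the slope from below by barriers that blow up while giving away only a summable part of the range of $u$. For an increasing path, a change of time turns \eqref{e:burgers} into the Burgers equation with variable viscosity, whose asymptotics have been studied in acoustics \cite{CS}. No such reduction exists for an oscillating path, and Theorem \ref{t:shock} treats that case directly.

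Section \ref{s:prelim} fixes the notion of solution and section \ref{s:char} contains the two basic computations. The decay of oscillation is proved in section \ref{s:osc} and iterated in section \ref{s:cont}. Shocks are constructed in section \ref{s:shocks}, and random paths are treated in section \ref{s:fbm}. Our characterization is in terms of moduli of continuity. We do not obtain a necessary and sufficient condition for each individual path.

\section{Preliminaries}\label{s:prelim}

If $W\in C^1$, then \eqref{e:main} has a unique bounded solution for each $u_0\in L^\infty$. It stays between the essential infimum and supremum of $u_0$. For $t>0$ it is smooth in $x$, and it is $C^1$ in $t$ together with its space derivatives. We call it the classical solution.

\begin{definition}
A function $u$ is a \emph{pathwise solution} of \eqref{e:main} with initial value $u_0$ if there are $C^1$ paths $W^j$, converging uniformly to $W$, whose classical solutions $u^j$ with initial value $u_0$ satisfy $u^j(\cdot,t)\to u(\cdot,t)$ in $L^1_{\rm loc}$ for every $t$.
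\end{definition}

The solutions in \cite{GS} are constructed by this approximation. We will not use any uniqueness theorem. Statements about continuity or jumps of $u(\cdot,t)$ refer to a suitable representative.

Our examples have $n=m=1$. By a \emph{decreasing profile} we mean a smooth function $u_0:\R\to\R$, bounded together with all its derivatives, with $u_0'<0$. We write $u_\pm=u_0(\pm\infty)$. For such data a classical solution satisfies $u_x<0$ and tends to $u_\pm$ as $x\to\pm\infty$, uniformly in $t$. The next lemma is proved in the appendix.

\begin{lemma}[monotone solutions]\label{l:monotone}
Let $u_0$ be a decreasing profile and let $W^j\in C^1$ converge uniformly to $W$. Then $u^j(x,t)\to u_\pm$ as $x\to\pm\infty$, uniformly in $j$ and $t$. Moreover, a subsequence of $u^j$ converges in $C([0,1];L^1_{\rm loc})$. In particular, a pathwise solution exists.
\end{lemma}

For a $C^1$ path it is convenient to write the equation as
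\begin{equation}\label{e:Z}
u_t+Z_t(u,t)\cdot\nabla u=\Delta u,\qquad Z(\xi,t)=A'(\xi)(W_t-W_s),
\end{equation}
where $s$ is any fixed time. Subscripts on $Z$ denote partial derivatives. In sections \ref{s:char} and \ref{s:osc}, $Z(\xi,t)$ can be any $\R^n$-valued function that is smooth in $\xi$ and $C^1$ in $t$, and $u$ is a classical solution of the first equation in \eqref{e:Z}. No estimate will depend on $Z_t$.

This class of equations is invariant under parabolic scaling and under affine changes of $u$. Also, $u(x+Z(0,t),t)$ solves the equation with $Z(\xi,t)-Z(0,t)$ in place of $Z$.

\section{Test functions that follow the characteristics}\label{s:char}

Given a smooth function $\psi(y,t)$, we compare it with $u$ through
\begin{equation}\label{e:z}
z(x,t)=\psi\big(x-Z(u(x,t),t),\,t\big)-u(x,t).
\end{equation}
Derivatives of $\psi$ are always evaluated at $y=x-Z(u,t)$. We have
\begin{equation}\label{e:gradz}
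\nabla z=\nabla\psi-J\,\nabla u,\qquad J=1+Z_\xi\cdot\nabla\psi .
\end{equation}

\begin{lemma}[contact points]\label{l:contact}
Assume that $|Z_\xi|,|Z_{\xi\xi}|\le N$ on the range of $u$, that $|\nabla\psi|,|D^2\psi|\le\delta$, and that $N\delta\le1/2$. If $z$ has an interior local maximum at $(x_0,t_0)$ relative to the times $t\le t_0$, then at that point
\[
\psi_t-\Delta\psi\ge-6N\delta^2(1+\delta).
\]
\end{lemma}

\begin{proof}
From \eqref{e:Z} and \eqref{e:gradz},
\begin{align*}
z_t&=\psi_t-Z_t\cdot\nabla z-J\Delta u,\\
\Delta z&=\Delta\psi-2D^2\psi(Z_\xi,\nabla u)+\big(D^2\psi(Z_\xi,Z_\xi)-Z_{\xi\xi}\cdot\nabla\psi\big)|\nabla u|^2-J\Delta u .
\end{align*}
At the maximum $\nabla z=0$. The term containing $Z_t$ thus vanishes, and $|\nabla u|\le2\delta$ because $J\ge1/2$. Subtracting the two identities,
\[
0\le z_t-\Delta z\le\psi_t-\Delta\psi+4N\delta^2+4N^2\delta^3+4N\delta^3 .
\]
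The claim follows from $N\delta\le1/2$.
\end{proof}

The same cancellation takes place in integral form. Let $\varphi(y,\xi,t)$ be Lipschitz, compactly supported in $y$ and zero for large $\xi$. Set
\[
\Phi(x,t)=\int_{u(x,t)}^\infty\varphi\big(x-Z(\xi,t),\xi,t\big)\dd\xi .
\]
Differentiating and using \eqref{e:Z}, we get
\[
\Phi_t+\dv\int_u^\infty Z_t\,\varphi\dd\xi=\int_u^\infty\varphi_t\dd\xi-\varphi\big(x-Z(u,t),u,t\big)\,\Delta u .
\]
Hence, if the integrands are supported inside the domain of $u$,
\begin{equation}\label{e:identity}
\frac{\mathrm d}{\mathrm dt}\int\Phi\dd x=\int\!\!\int_u^\infty\varphi_t\dd\xi\dd x+\int\nabla u\cdot\nabla\Big[\varphi\big(x-Z(u,t),u,t\big)\Big]\dd x .
\end{equation}

\begin{lemma}[energy inequality]\label{l:energy}
Let $u\ge0$ solve \eqref{e:Z} in $B_4\times[0,t_1]$, with
\begin{equation}\label{e:small}
Z(0,t)=0,\qquad |Z_\xi(\xi,t)|\le\eps\le\tfrac14\quad\text{for }0\le\xi\le2 .
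\end{equation}
Assume that $\psi\le2$, that $\psi\le0$ for $|y|\ge3$, and that $\eps|\nabla\psi|\le1/2$. Then
\[
\sup_t\int z_+^2+\iint|\nabla z_+|^2\le C\int z_+^2(\cdot,0)+C\big(\|\nabla\psi\|_\infty^2+\|\psi_t\|_\infty\|\psi_+\|_\infty\big)\,|\{z>0\}|,
\]
where $C$ is an absolute constant and the last measure is taken in $B_4\times[0,t_1]$.
\end{lemma}

\begin{proof}
We use \eqref{e:identity} with $\varphi=(\psi(y,t)-\xi)_+$ for $\xi\ge0$. The function $\xi\mapsto\psi(x-Z(\xi,t),t)-\xi$ has slope between $-3/2$ and $-1/2$ on $[0,2]$, and it is negative for $\xi>2$. Therefore
\[
\tfrac13z_+^2\le\Phi\le z_+^2,\qquad\int_u^\infty\varphi_t\dd\xi\le2z_+\|\psi_t\|_\infty .
\]
The bracket in \eqref{e:identity} equals $z_+$. Where $z>0$ we have $1/2\le J\le3/2$, so
\[
\nabla u\cdot\nabla z=J^{-1}(\nabla\psi-\nabla z)\cdot\nabla z\le|\nabla\psi|^2-\tfrac13|\nabla z|^2 .
\]
It remains to integrate in time and to use $z_+\le\|\psi_+\|_\infty$.
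\end{proof}

\section{The decay of oscillation lemma}\label{s:osc}

In this section all constants depend only on $n$. We first pass from information in measure to a pointwise bound when the noise has small amplitude.

\begin{lemma}[from measure to a ball]\label{l:measure}
There are $\eps,\theta,t_0\in(0,1/4]$ with the following property. Let $u\ge0$ solve \eqref{e:Z} in $B_4\times[0,1]$, assume \eqref{e:small}, and assume
\[
|\{u(\cdot,0)\ge1\}\cap B_1|\ge|B_1|/2 .
\]
Then $u(\cdot,t_0)\ge\theta$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
Fix smooth cutoffs $\eta,\zeta$ with values in $[0,1]$. The first is supported in $B_3$ and equals $1$ on $B_{5/2}$. The second is supported in $B_{3/2}$ and equals $1$ on $B_1$.

For $0<\lambda\le1$, apply Lemma \ref{l:energy} with $\psi=2\lambda\eta$. On $\{u<\lambda\}\cap B_2$ we have $z=2\lambda-u$, and so
\begin{equation}\label{e:cacc}
\int_0^1\!\!\int_{B_2\cap\{u<\lambda\}}|\nabla u|^2\le C\lambda^2 .
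\end{equation}

Next we propagate the hypothesis for a short time. Take $\varphi=(1-\xi)_+\zeta(y)$ in \eqref{e:identity}. Then $\Phi$ vanishes outside $B_2$ and $\Phi=\frac12(1-u)_+^2\zeta(x)+O(\eps)$. The last integrand in \eqref{e:identity} vanishes outside $B_2\cap\{u<1\}$ and is at most $C(|\nabla u|+\eps|\nabla u|^2)$. By \eqref{e:cacc} with $\lambda=1$,
\[
\int(1-u(x,t))_+^2\,\zeta\dd x\le\int\zeta\dd x-\frac{|B_1|}2+C(\eps+\sqrt t).
\]
We fix $\eps$ and $t_0$ so that the last term is at most $|B_1|/4$ for $t\le t_0$. Then $\int_{B_2}\min(u,1)\dd x\ge|B_1|/8$ at those times. Thus there is $c_0\in(0,1)$ with
\[
|\{u(\cdot,t)\ge c_0\}\cap B_2|\ge c_0\qquad\text{for }0\le t\le t_0 .
\]

Let $Q=B_2\times[0,t_0]$ and $\lambda\le c_0$. De Giorgi's isoperimetric inequality on each time slice, followed by \eqref{e:cacc}, gives
\[
\lambda\,|\{u\le\lambda/2\}\cap Q|\le C\iint_{Q\cap\{\lambda/2<u<\lambda\}}|\nabla u|\le C\lambda\,|\{\lambda/2<u<\lambda\}\cap Q|^{1/2}.
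\]
We divide by $\lambda$, square, and add over $\lambda=c_0,c_0/2,\dots$ to obtain
\begin{equation}\label{e:shrink}
|\{u\le2^{-i}c_0\}\cap Q|\le C/\sqrt i\qquad\text{for }i\ge1 .
\end{equation}

Finally, let $\lambda=2^{-i}c_0$ and let $z_k$ be given by \eqref{e:z} with
\[
\psi_k=\lambda\left(\frac t{t_0}\,\zeta(y)-\frac12+2^{-k-1}\right),\qquad0\le t\le t_0 .
\]
Put $Y_k=|\{z_k>0\}|$. We have $z_k\le0$ at $t=0$, and $\{z_0>0\}\subset\{u<\lambda\}\cap Q$. Lemma \ref{l:energy} and the parabolic Sobolev inequality yield
\[
(2^{-k-2}\lambda)^{2+4/n}\,Y_{k+1}\le\iint(z_k)_+^{2+4/n}\le C(\lambda^2Y_k)^{1+2/n}.
\]
The powers of $\lambda$ cancel, so $Y_k\to0$ if $Y_0$ is below a dimensional constant. By \eqref{e:shrink} this is the case for a fixed large $i$. We conclude that
\[
u(x,t_0)\ge\lambda\big(\zeta(x-Z(u,t_0))-\tfrac12\big).
\]
For $x\in B_{1/2}$, either $u(x,t_0)>2$ or the value of $\zeta$ here is $1$. The lemma holds with $\theta=\lambda/2$.
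\end{proof}

Noise of any amplitude is small when it acts on a thin enough range of values of $u$. The previous lemma therefore gives a ball on which the solution is separated from one of its extreme values. A Gaussian barrier then spreads this separation.

\begin{lemma}[decay of oscillation]\label{l:osc}
There is $R_0\ge1$ such that the following holds for $R\ge R_0$. Let $u$ solve \eqref{e:Z} in $B_{8R}\times[0,1]$ with $0\le u\le1$. Assume $Z(\cdot,0)=0$ and $|Z|,|Z_\xi|,|Z_{\xi\xi}|\le R$ for $0\le\xi\le1$. Then
\[
\osc_{B_R\times[3/4,1]}u\le1-e^{-24R^2}.
\]
\end{lemma}

\begin{proof}
Replacing $u$ by $1-u$ if necessary, we may assume that $u(\cdot,0)\ge1/2$ on half of $B_1$. The function $\frac R\eps u(x+Z(0,t),t)$ solves \eqref{e:Z} with $Z(\eps\xi/R,t)-Z(0,t)$ in place of $Z$, and this satisfies \eqref{e:small}. By Lemma \ref{l:measure},
\begin{equation}\label{e:ball}
u(x,t_0)\ge\theta\eps/R\qquad\text{if }|x-Z(0,t_0)|<1/2 .
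\end{equation}

Let $g$ solve the heat equation for $t\ge t_0$, starting from a fixed nonzero smooth function with values in $[0,1]$ and support in $B_{1/4}$. Put $\sigma=e^{-8R^2}$. For $R_0$ large, the formula for the heat kernel gives
\begin{align*}
g&\le Ce^{-(7R-1/4)^2/4}<\sigma&&\text{if }|y|\ge7R,\ t_0\le t\le1,\\
g&\ge c\,e^{-(2R+1/4)^2}\ge3\sigma&&\text{if }|y|\le2R,\ 3/4\le t\le1 .
\end{align*}
Define $z$ by \eqref{e:z} with
\[
\psi=\sigma^2\big(g-\sigma(1+t)\big).
\]
We claim that $z<0$ in $B_{8R}\times[t_0,1]$.

On $|x|=8R$ we have $|y|\ge7R$, so $\psi<0$ and $z<0$. Suppose that $z\ge0$ at some point with $t=t_0$. There $u\le\sigma^2$ and $|x-Z(u,t_0)|<1/4$. Then $|x-Z(0,t_0)|<1/4+R\sigma^2<1/2$, which contradicts \eqref{e:ball} for $R_0$ large.

If the claim failed, $z$ would thus reach zero for the first time at an interior point. Lemma \ref{l:contact}, with $N=R$ and $\delta=C\sigma^2$, would give
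\[
-\sigma^3=\psi_t-\Delta\psi\ge-CR\sigma^4 .
\]
This is false for $R_0$ large, and the claim is proved.

In $B_R\times[3/4,1]$ we have $|y|\le2R$, and therefore $u>\psi\ge\sigma^3$.
\end{proof}

\section{Continuity}\label{s:cont}

For $0<\tau\le T\le1$ we write
\[
\omega_T(\tau)=\max\{|W_t-W_s|:\ T-\tau\le s\le t\le T\}.
\]

\begin{thm}[integral test for continuity]\label{t:continuity}
Let $u$ be a pathwise solution of \eqref{e:main}. There is a constant $C_0$, depending only on $A$ and $\|u_0\|_\infty$, such that $u(\cdot,T)$ is uniformly continuous at every time $T\in(0,1]$ for which
\begin{equation}\label{e:pointtest}
\int_0^T\exp\left(-C_0\,\frac{\omega_T(\tau)^2}\tau\right)\frac{\mathrm d\tau}\tau=\infty .
\end{equation}
\end{thm}

\begin{proof}
Choose $L>0$ that bounds the function $\xi\mapsto A'(a+(b-a)\xi)$ and its first two derivatives on $[0,1]$, for all $|a|,|b|\le\|u_0\|_\infty$. For $4^{-k}<T$ set
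\[
M_k=2^k\omega_T(4^{-k}),\qquad R_k=R_0+LM_k,\qquad r_k=2^{-k}R_k .
\]
The radii $r_k$ decrease to zero.

Fix $k$ and $x_0$, and let $u^j$ be the approximating solutions. We rescale the cylinder $B_{8r_k}(x_0)\times[T-4^{-k},T]$ to $B_{8R_k}\times[0,1]$ and normalize the range of $u^j$ on it to $[0,1]$. Taking $s=T-4^{-k}$ in \eqref{e:Z}, the new $Z$ and its first two $\xi$-derivatives are bounded by $LM_k+o(1)$ as $j\to\infty$. For large $j$, independently of $x_0$, Lemma \ref{l:osc} gives
\begin{equation}\label{e:step}
\osc_{B_{r_k}(x_0)\times[T-4^{-k-1},T]}u^j\le\big(1-e^{-24R_k^2}\big)\osc_{B_{8r_k}(x_0)\times[T-4^{-k},T]}u^j .
\end{equation}

These cylinders need not be nested for consecutive $k$, so we pass to a subsequence. Fix an admissible $k_0$, and let $k_{i+1}$ be the first $k$ with $8r_k\le r_{k_i}$. Applying \eqref{e:step} finitely many times and letting $j\to\infty$, we get
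\begin{equation}\label{e:product}
\osc_{B_{r_{k_I}}(x_0)}u(\cdot,T)\le2\|u_0\|_\infty\prod_{i=0}^I\big(1-e^{-24R_{k_i}^2}\big).
\end{equation}

The omitted scales carry little weight. If $k_i\le k<k_{i+1}$, then $8R_k\ge2^{k-k_i}R_{k_i}$, and hence
\[
\sum_{k_i\le k<k_{i+1}}e^{-24(8R_k)^2}\le2e^{-24R_{k_i}^2}.
\]
Also $24(8R_k)^2\le3072(R_0^2+L^2M_k^2)$, and $\omega_T(\tau)^2/\tau\ge M_k^2/4$ for $4^{-k}\le\tau\le4^{-k+1}$. With $C_0=4\cdot3072\,L^2$, condition \eqref{e:pointtest} therefore implies $\sum_ie^{-24R_{k_i}^2}=\infty$. The product in \eqref{e:product} tends to zero, and it does not depend on $x_0$.
\end{proof}

\begin{remark}\label{r:liminf}
If $\omega_T(\tau_0)\le M\sqrt{\tau_0}$, then $\omega_T(\tau)^2/\tau\le2M^2$ on $[\tau_0/2,\tau_0]$. So \eqref{e:pointtest} holds, whatever $C_0$ is, as soon as $\liminf_{\tau\to0}\omega_T(\tau)/\sqrt\tau<\infty$. An arbitrarily sparse sequence of good scales is enough.
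\end{remark}

\section{Beyond the threshold. Formation of shocks}\label{s:shocks}

In this section $n=m=1$ and $u_0$ is a decreasing profile. Suppose that its range contains $[-1,1]$. For a classical solution, let $X(\xi,t)$ be the point where $u(\cdot,t)=\xi$, and let
\[
p(\xi,t)=-u_x(X(\xi,t),t)>0,\qquad q=1/p=-X_\xi,\qquad|\xi|\le1 .
\]
Since $u_{xx}=pp_\xi$, the equation becomes $X_t=A'(\xi)\dot W+p_\xi$. Differentiating in $\xi$ gives the equivalent equations
\begin{equation}\label{e:crocco}
q_t=-p_{\xi\xi}-A''(\xi)\dot W,\qquad p_t=p^2\big(p_{\xi\xi}+A''(\xi)\dot W\big).
\end{equation}
The solution drops from $1/2$ to $-1/2$ over an interval of length $\int_{-1/2}^{1/2}q\dd\xi$. We will force this length to vanish.

In the first theorem the path only has to stay below a cusp. It may oscillate arbitrarily underneath it.

\begin{thm}[shocks for oscillating paths]\label{t:shock}
Let $u_0$ be a decreasing profile whose range contains a point where $A''>0$, and let $0<\gamma<1/2$. There is $K$, depending only on $A$, $u_0$ and $\gamma$, with the following property. If $T\in[1/2,1]$ and
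\begin{equation}\label{e:cusp}
W_T-W_t\ge K(T-t)^\gamma\qquad\text{for }0\le t\le T,
\end{equation}
then every pathwise solution with initial value $u_0$ has a jump discontinuity at time $T$.
\end{thm}

\begin{proof}
After an increasing affine change of $u$, the range of $u_0$ contains $[-1,1]$ and $A''>0$ on $[-1,1]$. Let $W^j$ be the approximating paths and $\eps_j=\|W^j-W\|_\infty$. We write $p,q$ for the functions associated with $u^j$. Set $\tau=T-t$, $\beta=\frac14-\frac\gamma2>0$, and
\[
E(t)=W_T-W^j_t-K\tau^\gamma+\eps_j,\qquad\phi=\tfrac12(1+\tau^\beta)-\xi^2,\qquad P=\lambda\tau^{-1/2}\phi^2 .
\]
By \eqref{e:cusp}, $E\ge0$. In the region $\{\phi\ge0,\ 0\le t<T\}$, which is contained in $\{|\xi|\le1\}$, we use the barrier
\[
G=\frac1{A''(\xi)}\,\frac P{1+EP}.
\]
Since $G\le P/A''$ and $T\ge1/2$, we can fix $\lambda>0$, depending only on $A$ and $u_0$, so that $G<p$ at $t=0$. Where $\phi=0$ we have $G=0<p$.

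The barrier has a second derivative bound that does not involve $E$. Indeed, $F=P/(1+EP)$ satisfies
\[
F\le P,\qquad|F_\xi|\le|P_\xi|,\qquad|F_{\xi\xi}|\le|P_{\xi\xi}|+\frac{2EP_\xi^2}{(1+EP)^3}\le|P_{\xi\xi}|+\frac{2P_\xi^2}P,
\]
and $P_\xi^2/P=4\lambda\tau^{-1/2}\phi_\xi^2$. Hence
\begin{equation}\label{e:G2}
|G_{\xi\xi}|\le C\lambda\tau^{-1/2}\le C\lambda\tau^{\gamma-1},
\end{equation}
where here and below $C$ depends only on the normalized flux and on $\gamma$. We also compute
\[
\partial_t\frac1P=\frac{\tau^{-1/2}}{\lambda\phi^2}\left(\frac{\beta\tau^\beta}\phi-\frac12\right).
\]
This is negative only where $\phi>2\beta\tau^\beta$. Thus
\begin{equation}\label{e:Pt}
\partial_t\frac1P\ge-C\lambda^{-1}\tau^{-1/2-2\beta}=-C\lambda^{-1}\tau^{\gamma-1}.
\end{equation}

Suppose that $p$ touches $G$ for the first time at some $t<T$. At the contact point $\phi>0$, $p_{\xi\xi}\ge G_{\xi\xi}$ and $q_t\ge\partial_t(1/G)$. Since $1/G=A''(E+1/P)$, the first equation in \eqref{e:crocco} gives
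\[
-G_{\xi\xi}-A''\dot W^j\ge A''\left(-\dot W^j+K\gamma\tau^{\gamma-1}+\partial_t\frac1P\right).
\]
The terms with $\dot W^j$ cancel. By \eqref{e:G2} and \eqref{e:Pt} we are left with $K\le C(\lambda+\lambda^{-1})$. We choose $K$ larger than this, so that $p>G$ throughout the region.

For $|\xi|\le1/2$ we have $\phi\ge1/4$. Letting $t\to T$ in $q\le A''(E+1/P)$, we find $q(\xi,T)\le C\eps_j$. So the decreasing function $u^j(\cdot,T)$ drops by $1$ over an interval of length at most $C\eps_j$. These intervals stay in a bounded set by Lemma \ref{l:monotone}. The limit $u(\cdot,T)$ therefore has a jump of size at least $1$.
\end{proof}

To reach the threshold, the part of the range lost at each scale has to be as small as the gain in Lemma \ref{l:osc}. This requires a different barrier.

\begin{thm}[the sharp modulus of continuity]\label{t:sharp}
Let $h$ be a continuous, concave, increasing function on $[0,1]$ with $h(0)=0$. The following are equivalent.
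\begin{enumerate}
\item The integral in \eqref{e:test} diverges for every $C>0$.
\item For all $n$, $m$ and $A$, all bounded $u_0$, and every path with $|W_t-W_s|\le h(|t-s|)$, every pathwise solution of \eqref{e:main} is continuous in $x$ at each time $T\in(0,1]$.
\end{enumerate}
If they fail, there are a path with modulus $h$ and a solution of \eqref{e:burgers}, starting from a decreasing profile, which is classical for $t<1$ and has a jump at $t=1$.
\end{thm}

\begin{proof}
The first statement implies the second by Theorem \ref{t:continuity}, because $\omega_T\le h$.

Assume now that the integral converges for some $C$. Let $\tau_k=2^{-k}$ and $N_k=h(\tau_k)/\sqrt{\tau_k}$. Since $h(\tau)^2/\tau\le2N_k^2$ on $[\tau_{k+1},\tau_k]$, we have $\sum_ke^{-2CN_k^2}<\infty$. In particular $\inf_kN_k>0$.

We first replace $h$ by the smaller function
\[
\tilde h(\tau)=\tau^{1/4}\min_{\tau\le s\le1}s^{-1/4}h(s).
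\]
Clearly $\tau^{-1/4}\tilde h$ is nondecreasing, and $\tilde h/\tau$ is nonincreasing because $h/\tau$ is. The numbers $\tilde N_k=\tilde h(\tau_k)/\sqrt{\tau_k}$ satisfy $\tilde N_k\ge\min_{i\le k}2^{(k-i-1)/4}N_i$. Consequently
\begin{equation}\label{e:series}
\sum_ke^{-4C\tilde N_k^2}\le\sum_i\sum_{l\ge0}\exp\big(-2C\,2^{l/2}N_i^2\big)<\infty .
\end{equation}

Define the path by $W_0=0$ and
\[
\dot W_t=\frac{\tilde h(1-t)}{4(1-t)}.
\]
It has modulus $h$, since $0\le W_t-W_s\le\int_0^{t-s}\frac{\tilde h(\tau)}{4\tau}\dd\tau\le\tilde h(t-s)$ for $s\le t$. We take the flux $A(\xi)=\kappa\xi^2/2$, so that $\kappa u$ solves \eqref{e:burgers}. Put
\[
t_k=1-\tau_k,\qquad\lambda_k=\frac{\kappa\,\tilde h(\tau_k)}{20\,\tau_k},\qquad\mu_k=e^{-\lambda_k^2\tau_k/4}=e^{-\kappa^2\tilde N_k^2/1600}.
\]
By \eqref{e:series} we can fix $\kappa$ so large that $\sum_k\mu_k\le1$. Note that $\lambda_{k+1}\le2\lambda_k$, that $\lambda_k\to\infty$, and that $\kappa\dot W\ge5\lambda_k$ on $[t_k,t_{k+1}]$. Let
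\[
a_0=1,\qquad a_{k+1}=a_k-\mu_k/2\ \ge\ 1/2,\qquad\phi_k=a_k-\xi^2 .
\]

Choose a decreasing profile whose range contains $[-1,1]$ and for which $p(\cdot,0)>\lambda_0$ on $[-1,1]$. The path is $C^1$ on $[0,1)$, so there is a classical solution up to time $1$. We claim that
\begin{equation}\label{e:induction}
p(\xi,t_k)>\lambda_k\phi_k(\xi)\qquad\text{for }|\xi|\le1\text{ and all }k .
\end{equation}
This holds for $k=0$. Assume it for $k$, and drop the index from $\lambda_k$, $\phi_k$ and $a_k$. On $[t_k,t_{k+1}]$, \eqref{e:crocco} gives
\begin{equation}\label{e:pineq}
p_t\ge p^2(p_{\xi\xi}+5\lambda).
\end{equation}
At a first contact of $p$ with $\lambda\phi$ we would have $\phi>0$, $p_t\le0$ and $p_{\xi\xi}\ge-2\lambda$, which contradicts \eqref{e:pineq}. Hence $p>\lambda\phi$ on the whole time interval.

We improve this bound in the set $\{\phi\ge0\}$ with the barrier
\[
P=\lambda\big(2\phi-\mu(t)\sqrt\phi\big),\qquad\mu(t)=e^{-\lambda^2(t-t_k)/2}.
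\]
Since $\phi\le1$, we have $P\le\lambda\phi<p$ at $t=t_k$. Also $P=0<p$ where $\phi=0$. Using $(\sqrt\phi)_{\xi\xi}=-a\phi^{-3/2}$, $p>\lambda\phi$ and $a\ge1/2$, we would get at a first contact point
\[
\tfrac12\lambda^3\mu\sqrt\phi=P_t\ge p_t\ge p^2\big(\lambda+\lambda\mu a\phi^{-3/2}\big)>\tfrac12\lambda^3\mu\sqrt\phi .
\]
This is impossible, so $p>P$ up to time $t_{k+1}$. At that time $\mu=\mu_k$. Wherever $\phi_{k+1}\ge0$, it follows that
\[
p(\xi,t_{k+1})>2\lambda_k\big(\phi_k-\mu_k/2\big)\ge\lambda_{k+1}\phi_{k+1}.
\]
Elsewhere \eqref{e:induction} is trivial. This completes the induction.

By \eqref{e:induction}, $u(\cdot,t_k)$ drops from $1/2$ to $-1/2$ over an interval of length at most $4/\lambda_k$. Apply Lemma \ref{l:monotone} to $C^1$ paths $W^j\to W$ that agree with $W$ on $[0,t_j]$. It shows that these intervals stay in a bounded set, and that $u$ extends to $t=1$ as a pathwise solution in $C([0,1];L^1_{\rm loc})$. Since $\lambda_k\to\infty$, the function $u(\cdot,1)$ has a jump of size at least $1$.
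\end{proof}

\section{Fractional Brownian paths}\label{s:fbm}

Let $W$ be a real fractional Brownian motion with Hurst index $H\in(0,1)$. We use its self-similarity, the stationarity and reversibility of its increments, and its H\"older continuity of every order below $H$. We also use that smooth functions on $[0,1]$ vanishing at $0$ belong to its Cameron--Martin space. The only deeper input is Molchan's theorem \cite{M}:
\begin{equation}\label{e:molchan}
\Prob\Big(\max_{[0,S]}W\le1\Big)=S^{-(1-H)+o(1)}\qquad\text{as }S\to\infty .
\end{equation}

Let $\mathcal R$ be the set of $t\in[0,1]$ with $W_t=\max_{[0,t]}W$, and let $\nu$ be the Stieltjes measure of the running maximum. The measure $\nu$ is carried by $\mathcal R$. This set is known to have Hausdorff dimension $H$ \cite{BCSW}. We need the following one-sided growth at its typical points.

\begin{lemma}[growth before a record]\label{l:record}
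Let $H<\gamma<1$. Almost surely, $\mathcal R$ has Hausdorff dimension at most $H$, and for $\nu$-almost every $T\in[1/2,1]$,
\[
\lim_{\tau\to0^+}\tau^{-\gamma}(W_T-W_{T-\tau})=+\infty .
\]
\end{lemma}

\begin{proof}
Fix a dyadic number $t_*>0$ and exponents $H'<H<\gamma_1<\gamma_2<\gamma$. Almost surely, for large $k$, an interval $[t,t+2^{-k}]$ can meet $\mathcal R$ only if
\[
\max_{0\le s\le t}(W_{t-s}-W_t)\le2^{-kH'}.
\]
For $t\ge t_*$, scaling and \eqref{e:molchan} bound the probability of this inequality by $2^{-k(H'(1-H)/H+o(1))}$. Choose $H'$ so that $1-H'(1-H)/H<\gamma_1$. By Markov's inequality and the Borel--Cantelli lemma, for all large $k$, at most $2^{k\gamma_1}$ dyadic subintervals of $[t_*,1]$ of length $2^{-k}$ meet $\mathcal R$. As $t_*>0$ and $\gamma_1>H$ can be taken arbitrarily close to $0$ and $H$, the dimension of $\mathcal R$ is at most $H$.

Now take $t_*=1/2$. In any one of these intervals, the points $T$ with $\nu([T-2^{-k},T])<2^{-k\gamma_2}$ have total $\nu$-measure at most $2^{-k\gamma_2}$. Since $\sum_k2^{k(\gamma_1-\gamma_2)}<\infty$, for $\nu$-almost every $T\in[1/2,1]$ this inequality holds for only finitely many $k$. For such a $T\in\mathcal R$ and small $\tau$,
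\[
W_T-W_{T-\tau}\ge\nu([T-\tau,T])\ge(\tau/2)^{\gamma_2}.\qedhere
\]
\end{proof}

\begin{thm}[shocks for $H<1/2$]\label{t:fbm}
Let $n=m=1$ and $H<1/2$. Let $u_0$ be a decreasing profile, and assume that $A$ is not affine on its range. Then, with positive probability, there is a set of times of Hausdorff dimension $H$ at each of which every pathwise solution has a jump.

For the Burgers equation \eqref{e:burgers} this dimension is optimal. Almost surely, every pathwise solution starting from $u_0$ is Lipschitz in $x$ outside a closed set of times of dimension at most $H$.
\end{thm}

\begin{proof}
Replacing $(A,W)$ by $(-A,-W)$ if necessary, we may assume that $A''>0$ somewhere in the range of $u_0$. Fix $\gamma\in(H,1/2)$ and let $K$ be the constant of Theorem \ref{t:shock}. For $0<\tau_1<1/2$, set
\[
\mathcal G=\big\{T\in\mathcal R\cap[1/2,1]:\ W_T-W_{T-\tau}\ge K\tau^\gamma\text{ for }0\le\tau\le\tau_1\big\}.
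\]
We have $\nu([1/2,1])>0$ with positive probability. By Lemma \ref{l:record}, there is a deterministic $\tau_1$ for which $\nu(\mathcal G)>0$ with positive probability. The H\"older continuity of $W$ gives $\nu(I)\le C|I|^{H'}$ for all intervals $I$ and each $H'<H$. Hence $\mathcal G$ has dimension $H$ almost surely on that event.

The shifted path $W_t+K\tau_1^{\gamma-1}t$ satisfies \eqref{e:cusp} at every $T\in\mathcal G$. For $T-t\le\tau_1$ this follows from the definition of $\mathcal G$. For $T-t\ge\tau_1$ the added drift suffices, because $W_T\ge W_t$. By the Cameron--Martin theorem, the law of the shifted path is equivalent to that of $W$. So, with positive probability, $W$ itself satisfies \eqref{e:cusp} on a set of times of dimension $H$. Theorem \ref{t:shock} gives the first statement.

For the second we use the argument of \cite{GG}. For a $C^1$ path, $w=-u_x$ solves
\[
w_t+\dot Wuw_x-w_{xx}=\dot Ww^2 .
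\]
Let $s$ be a maximum point of $W$ on $[0,T]$. The function $(W_s+\eps-W_t)^{-1}$ solves the same equation on $[s,T]$, and for small $\eps>0$ it exceeds $w$ at time $s$. The comparison principle, and the same argument for $u_x$ starting at a minimum point of $W$, give
\[
-\frac1{\max_{[0,T]}W-W_T}\le u_x(\cdot,T)\le\frac1{W_T-\min_{[0,T]}W}.
\]
These bounds pass to pathwise solutions. Thus $u(\cdot,T)$ is Lipschitz unless $T$ is a record time of $W$ or of $-W$. Both record sets are closed and have dimension at most $H$ by Lemma \ref{l:record}.
\end{proof}

\begin{remark}\label{r:half}
The restriction $H<1/2$ is necessary. If $H\ge1/2$, then almost surely the condition of Remark \ref{r:liminf} holds at every $T\in(0,1]$, and Theorem \ref{t:continuity} applies. For $H>1/2$ this is immediate from H\"older continuity. The verification for $H=1/2$ is in the appendix.
\end{remark}

\begin{remark}
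If $A:\R\to\R^n$ is not affine, then $e\cdot A$ is not affine for some unit vector $e$. Solutions depending only on $x\cdot e$ give shocks in every dimension. Moreover, $u$ is the derivative of a solution $U$ of $\mathrm dU+A(U_x)\circ\mathrm dW=U_{xx}\dd t$ at the level of the approximations. In our examples, any locally uniform limit of these approximations has a corner. Thus the uniformly parabolic Hamilton--Jacobi equations of \cite{LS} admit no a priori modulus of continuity for the gradient under general continuous paths.
\end{remark}

\section*{Appendix}

\subsection*{Proof of Lemma \ref{l:monotone}}

Fix $0\le s<t_1\le1$ and take $Z=A'(\xi)(W^j_t-W^j_s)$. Let $N$ bound $|Z|$, $|Z_\xi|$ and $|Z_{\xi\xi}|$ for $u_+\le\xi\le u_-$ and $s\le t\le t_1$. We can take $N$ independent of $j$, and $N\to0$ as $t_1-s\to0$.

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Given $x_0\in\R$ and $r,\eps>0$, define $z$ by \eqref{e:z} with $u=u^j$ and
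\[
\psi(y,t)=u_++\big(u^j(x_0,s)-u_+\big)\,\chi\Big(\frac{y-x_0}r\Big)-\eps-b\,(t-s).
\]
Here $b=5\delta(1+\delta)$, where $\delta=C(r^{-1}+r^{-2})$ bounds $|\psi_y|$ and $|\psi_{yy}|$.

By monotonicity, $z\le-\eps$ at time $s$. Also $z<0$ for large $|x|$, uniformly in $t$. If $N\delta\le1/2$, Lemma \ref{l:contact} would give $-b\ge-\delta-3\delta(1+\delta)$ at a first zero of $z$, which is false. So $z<0$ up to time $t_1$. Letting $\eps\to0$, and arguing in the same way from above, we obtain
\[
u^j(x_0+r+N,t_1)-b\,(t_1-s)\le u^j(x_0,s)\le u^j(x_0-r-N,t_1)+b\,(t_1-s)
\]
whenever $N\delta\le1/2$.

Taking $s=0$ and $r$ large makes $b$ as small as we wish, which proves that the limits at infinity are uniform. Taking $r$ small, and then $t_1-s$ small, shows that the $u^j$ are equicontinuous in time with values in $L^1_{\rm loc}$. Helly's theorem and the Arzel\`a--Ascoli theorem give the convergent subsequence. \qed

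\subsection*{The case $H=1/2$ of Remark \ref{r:half}}

Extend $W$ to a two-sided Brownian motion. Fix $N\ge1$ and $T'\in4^{-2N}\mathbb Z\cap(0,1]$. For $N-1\le i<2N$, let $X_i$ be $2^i$ times the oscillation of $W$ on $[T'-4^{-i},T'-4^{-i-1}]$. Let $X_{2N}$ be $2^{2N}$ times its oscillation on $[T'-4^{-2N},T']$.

These variables are independent and $\mathbb Ee^{X_i}\le C$. Hence $\Prob(\sum_iX_i>C_1N)\le32^{-N}$ for a large absolute constant $C_1$. There are $16^N$ choices of $T'$. Almost surely, for all large $N$, we therefore have $\sum_iX_i\le C_1N$ for every $T'$.

Given $T\in(0,1]$, choose $T'$ with $T'-4^{-2N}<T\le T'$. For $N\le k\le2N$ we have $2^k\omega_T(4^{-k})\le\sum_{i\ge k-1}2^{k-i}X_i$. Adding over $k$,
\[
\sum_{k=N}^{2N}2^k\omega_T(4^{-k})\le4C_1N .
\]
So $\liminf_{\tau\to0}\omega_T(\tau)/\sqrt\tau\le4C_1$ for all $T$ simultaneously. \qed

\end{document}
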